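\documentclass[a4paper,oneside,11pt]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\vc}{v_{\C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
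\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Complex manifolds with lattice actions]{Compact complex manifolds with a higher-rank lattice action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study holomorphic actions of lattices in higher-rank simple Lie groups on compact complex manifolds, with no K\"ahler assumption. The restricted root system gives a lower bound for the dimension of a manifold carrying an infinite action, and we prove that a manifold attaining this bound is a flag variety. In particular, if the dimension equals the real rank, the manifold is a projective space. This was known for K\"ahler manifolds by a theorem of Cantat and Zeghib. We also obtain the optimal dimension bound for all quasi-split groups. The proof pulls back small charts by contracting sequences of the lattice, and glues the resulting maximal charts.
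\end{abstract}

\maketitle

\section{Introduction}

According to Zimmer's program, a higher-rank lattice should have no infinite action on a closed manifold of small dimension, and its actions in the first possible dimension should be algebraic. This article deals with the holomorphic version of the problem, on arbitrary compact complex manifolds.

Let $\Gamma$ be a lattice in a simple Lie group $G$ of real rank at least $2$, and let $\alpha:\Gamma\to\Aut(M)$ be a holomorphic action with infinite image on a compact complex manifold of dimension $n$. When $M$ is K\"ahler, Cantat \cite{Can} and Cantat--Zeghib \cite{CZ} proved that $n\geq \Rk_{\R}G$, and that equality forces $M\simeq\C P^n$. The second paper also describes the case $n=\Rk_{\R}G+1$. Their method rests on Hodge theory, and on the fact that the automorphisms fixing a K\"ahler class form a group with finitely many components. These tools are not available for general complex manifolds, whose dynamics can be quite different. For instance, on a compact quotient of $\SL(2,\C)$ there are automorphisms of positive entropy which are isotopic to the identity.

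For smooth actions, Brown, Fisher and Hurtado \cite{BFH1,BFH2} proved Zimmer's conjecture for split groups, using the invariance principle of \cite{BRHW1}. Sharp bounds for many non-split groups followed in \cite{Zha,ABZ}. For split groups, Brown, Rodriguez Hertz and Wang \cite{BRHW2} classified the actions in the critical real dimension, and real-analytic actions of lattices of $\SL(n,\R)$ one dimension higher are the subject of \cite{RHW}. These results do not settle the holomorphic problem. A lattice of $\SL(n+1,\R)$ acting on a complex $n$-fold acts in real dimension $2n$, which is twice the critical one. In the model $\C P^n$, its dynamics concentrates on the proper submanifold $\R P^n$, and one has to reconstruct the whole manifold from this thin subset.

A way to pass from such local information to a global conclusion was found by Pecastaing \cite{Pec}, for actions preserving a projective or a conformal structure. He takes a sequence in $\Gamma$ which contracts an open set, and applies it backward to turn a small chart into a \emph{maximal} one, modeled on an entire affine patch. He then identifies the manifold by studying how maximal charts intersect. We follow this strategy, although a complex structure is not rigid and provides no local model to start with.

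\subsection{Main results}

Our first statement removes the K\"ahler hypothesis from the equality case of \cite{CZ}.

\begin{theorem}\label{thm:rank}
Let $G$ be a connected simple Lie group with finite center and real rank $n\geq2$, and let $\Gamma<G$ be a lattice. Let $M$ be a compact connected complex manifold of dimension $n$, and let $\alpha:\Gamma\to\Aut(M)$ be a holomorphic action.

If $\alpha(\Gamma)$ is infinite, then $M$ is biholomorphic to $\C P^n$, and $\g$ is isomorphic to $\mathfrak{sl}(n+1,\R)$ or $\mathfrak{sl}(n+1,\C)$.
\end{theorem}

This is the type $A$ case of a result which holds for every root system. By a \emph{flag variety} of a connected complex semisimple group we mean its quotient by a proper parabolic subgroup. For a simple group with root system $\Delta$, the least dimension $\delta(\Delta)$ of a flag variety is as follows.
\[
\begin{array}{c|cccccccc}
\Delta & A_\ell & B_\ell,\,C_\ell & D_\ell\ (\ell\geq4) & E_6&E_7&E_8&F_4&G_2\\ \hline
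\delta(\Delta)&\ell&2\ell-1&2\ell-2&16&27&57&15&5
\end{array}
\]
Let $\Sigma$ be the restricted root system of $G$ and let $\Sigma'=\{\beta\in\Sigma:2\beta\notin\Sigma\}$. We set $r(G)=\delta(\Sigma')$. This is the minimal resonant codimension of \cite{BRHW1}. Let $G_{\C}$ be the connected adjoint group with Lie algebra $\g\otimes\C$. It is simple, unless $\g$ is complex, in which case it has two isomorphic simple factors. We write $\s$ for the Lie algebra of a simple factor, and $\vc(G)$ for the least dimension of a flag variety of $G_{\C}$. The classification of real simple Lie algebras gives
\begin{equation}\label{eq:numbers}
\Rk_{\R}G\leq r(G)\leq\vc(G).
\end{equation}
The second inequality is an equality exactly when $\g$ is split, complex, or $\mathfrak{su}(p,p)$. For the other quasi-split algebras, namely $\mathfrak{su}(p,p+1)$, $\mathfrak{so}(p,p+2)$ with $p\geq3$, and $\mathfrak{e}_{6(2)}$, one has $\vc(G)=r(G)+1$.

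\begin{theorem}\label{thm:main}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ with finite center and real rank at least $2$. Let $\alpha:\Gamma\to\Aut(M)$ be a holomorphic action with infinite image on a compact connected complex manifold of dimension $n$.

Then $n\geq r(G)$. If $n=r(G)$, then $M$ is biholomorphic to a flag variety of $G_{\C}$. If in addition $\alpha(\Gamma)$ is not relatively compact in $\Aut(M)$, the biholomorphism can be chosen equivariant under a finite index subgroup of $\Gamma$, acting on the flag variety through $\Ad:G\to G_{\C}$.
\end{theorem}

Thus in the classical types $M$ is a projective space or a smooth quadric. The inequality $n\geq r(G)$ is a by-product of the method of \cite{BFH1,BFH2}, and we claim no novelty for it. The point of the theorem is the case of equality, which to our knowledge was open. It yields the holomorphic form of Zimmer's dimension conjecture for quasi-split groups.

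\begin{corollary}\label{cor:qs}
If $G$ is quasi-split, the least dimension of a compact complex manifold on which $\Gamma$ acts holomorphically with infinite image is $\vc(G)$.
\end{corollary}

\begin{remark}
Non-K\"ahler examples appear as soon as the dimension exceeds the rank. Indeed $\SL(n,\C)$, of real rank $n-1$, acts on the Hopf manifold $(\C^n\setminus\{0\})/\langle 2\,\mathrm{id}\rangle$.
\end{remark}

\begin{remark}
Infinite relatively compact images occur for uniform lattices having a compact Galois conjugate. For this reason the last assertion of Theorem \ref{thm:main} needs its hypothesis.
\end{remark}

\begin{remark}
When $G$ is not quasi-split, one still expects $n\geq\vc(G)$. Theorem \ref{thm:main} only gives $n>r(G)$ in that case, and we do not prove more.
\end{remark}

\subsection{Structure of the proof: attracting measures and maximal charts}

Let $P=ZAN$ be a minimal parabolic subgroup of $G$, and let $M^\alpha\to G/\Gamma$ be the suspension of the action. An ergodic $A$-invariant probability measure on $M^\alpha$ projecting to the Haar measure has fiberwise Lyapunov functionals $\chi_1,\dots,\chi_m\in\fa^*$, recalled in Section \ref{ss:suspension}. We call such a measure \emph{attracting} if it is $N$-invariant and if some $X$ in the open positive Weyl chamber satisfies $\chi_i(X)<0$ for all $i$.

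When $n=r(G)$ and the action is unbounded, known results provide an attracting measure. Most of the article is devoted to the following statement, in which the dimension is arbitrary.

\begin{theorem}\label{thm:attracting}
Let $\Gamma<G$ be as in Theorem \ref{thm:main}, acting holomorphically on a compact connected complex manifold $M$. Assume that $M^\alpha$ carries an attracting measure. Then there are a finite index subgroup $\Gamma'<\Gamma$, a flag variety $G_{\C}/Q$, and an injective $\Gamma'$-equivariant holomorphic map $G_{\C}/Q\to M$.
\end{theorem}

The measure yields a measurable equivariant map from the real flag manifold $G/P$ to finite subsets of $M$, together with contracting sequences in $\Gamma$. The basin of such a sequence carries a canonical finite-dimensional space of holomorphic functions. This space replaces the rigid structure of \cite{Pec}. The higher rank of $G$ forces its elements to be polynomial along the measurable map, which therefore has a holomorphic germ. Going backward, as in \cite{Pec}, we extend this germ to an entire big cell of $G_{\C}/P_{\C}$. Finally, complex big cells have connected intersections, so these maximal charts fit together.

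Other ideas are borrowed as well. The passage through a measurable boundary map is also the route of \cite{BRHW2}, and the finiteness of the fibers of the measure is the argument of \cite{RW}. Our space of functions is a form of the theory of non-stationary normal forms \cite{JV,BDM,KS,BEFR}, and we give a direct construction of what we need. The proof of polynomiality adapts the rationality step of Margulis' superrigidity theorem \cite{Mar}.

\subsection*{Plan of the article}

Section \ref{s:flags} collects facts on flag varieties. In Section \ref{s:basins} we study the basins attached to an attracting measure. Maximal charts are constructed in Section \ref{s:atlas} and glued in Section \ref{s:gluing}, which proves Theorem \ref{thm:attracting}. In Section \ref{s:existence} we produce an attracting measure and deduce the results stated above.

\subsection*{Conventions and notations}

Throughout, $G$, $\Gamma$ and $M$ are as in Theorem \ref{thm:main}, and $n=\dim_{\C}M$. We fix a maximal split torus $A=\exp\fa$ and a system of positive roots. The groups $N$ and $N^-$ correspond to the positive and negative roots, and $Z$ is the maximal compact subgroup of the centralizer of $A$. For $\beta\in\Sigma$, we denote by $U^\beta$ the connected subgroup with Lie algebra $\bigoplus_{c>0}\g^{c\beta}$. On Lie groups and their homogeneous spaces, ``almost every'' refers to the Lebesgue class. We freely use Moore's ergodicity theorem and Borel's density theorem \cite{Zim}.

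\section{Flag varieties and their big cells}\label{s:flags}

\subsection{The minimal dimension}

The following facts are classical.

\begin{lemma}\label{lem:minimal}
Let $S$ be a connected complex simple Lie group with root system $\Delta$, and let $\delta=\delta(\Delta)$.
\begin{enumerate}
\item A proper complex subalgebra $\h$ of the Lie algebra of $S$ has codimension at least $\delta$, and it is parabolic if equality holds.
\item If $S$ acts holomorphically and non-trivially on $M$, then $n\geq\delta$, and $M$ is a flag variety of $S$ if equality holds.
\item The orbit of a non-zero element of the real span of $\Delta$ under the Weyl group has more than $\delta$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $\h\neq0$. The orbit of $\h$ in the Grassmannian has dimension at most $\codim\h$, and its closure contains a closed orbit. The latter is not a point, because the adjoint representation is irreducible, so it is a flag variety. Hence $\codim\h\geq\delta$. If equality holds, the orbit of $\h$ is itself closed and $\h$ equals its normalizer, which is parabolic.

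(2) Apply (1) to the isotropy algebra of a point which is not fixed. If $n=\delta$, its orbit is a flag variety, hence is open and compact.

(3) The stabilizer of the element is conjugate to a proper standard parabolic subgroup of the Weyl group. So the orbit indexes the Bruhat cells of a flag variety, and there is at least one cell in each dimension.
\end{proof}

\subsection{Intersections of big cells}

Let $P_{\C}$ and $N^-_{\C}$ be the complexifications of $P$ and $N^-$ in $G_{\C}$. The variety $Y=G_{\C}/P_{\C}$ is projective and simply connected. It contains $Y_{\R}=G/P$ as a real form, that is, a real-analytic totally real submanifold of maximal dimension. Similarly $N^-$ is a real form of $N^-_{\C}$. We use the \emph{identity principle}: two holomorphic maps on a connected complex manifold coincide if they agree on a subset of positive measure of a real form.

For $g\in G$, the map
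\[
c_g:N^-_{\C}\to Y,\qquad c_g(u)=g^{-1}u^{-1}P_{\C},
\]
is a biholomorphism onto a Zariski open subset $Y_g$, called a \emph{big cell}. It sends $N^-$ onto a subset of full measure of $Y_{\R}$.

\begin{lemma}\label{lem:cells}
For all $g,g'\in G$, the intersection $Y_g\cap Y_{g'}$ is connected and contains almost every point of $Y_{\R}$. If $G_1\subset G$ has full measure, the cells $Y_g$ with $g\in G_1$ cover $Y$.
\end{lemma}

\begin{proof}
A non-empty Zariski open subset of $Y$ is connected, which gives the first claim. For $y\in Y$, the condition $gy\in Y_e$ defines a non-empty Zariski open subset of $G_{\C}$. Since $\Ad(G)$ is connected and Zariski dense in $G_{\C}$, this condition holds for almost every $g\in G$.
\end{proof}

\section{Basins of attraction in $M$}\label{s:basins}

\subsection{The suspension}\label{ss:suspension}

Let $M^\alpha$ be the quotient of $G\times M$ by the relation $(g,x)\sim(g\gamma^{-1},\gamma x)$. The group $G$ acts on it by $h\cdot(g,x)=(hg,x)$. Let $\cD\subset G$ be a Borel fundamental domain, and define $\gamma(g)\in\Gamma$ by $g\in\cD\gamma(g)$. Let $|\cdot|$ be a word length on $\Gamma$. We choose $\cD$ so that, for every compact set $C\subset G$,
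\begin{equation}\label{eq:integrable}
g\Gamma\longmapsto\sup_{h\in C}|\gamma(hg)\gamma(g)^{-1}|\quad\text{is integrable on }G/\Gamma .
\end{equation}
This is clear for uniform lattices. In general a Dirichlet domain works, by \cite{LMR} and \cite[\S2]{Sha}.

Let $d$ be the distance of a Hermitian metric on $M$, and put
\[
d_g(x,y)=d(\gamma(g)x,\gamma(g)y).
\]
Then $d_{g\gamma^{-1}}(\gamma x,\gamma y)=d_g(x,y)$. From a finite atlas we obtain holomorphic charts $\psi_x$, defined on the unit ball of $\C^n$, centered at $x$, uniformly bi-Lipschitz and Borel in $x$. There is a constant $C_0$ such that each $\gamma\in\Gamma$ is $e^{C_0|\gamma|}$-bi-Lipschitz. Hence $\psi_{\gamma x}^{-1}\gamma\psi_x$ is defined and bounded on a ball of radius $e^{-O(1+|\gamma|)}$. By Cauchy's estimates, its derivatives of any fixed order at $0$ are bounded by $e^{O(1+|\gamma|)}$.

Let $\mu$ be an ergodic $A$-invariant probability measure on $M^\alpha$ projecting to the Haar measure. By \eqref{eq:integrable}, Oseledets' theorem applies to the action of $A$ on the fiberwise tangent bundle, and on the fiberwise jet bundles. It gives distinct functionals $\chi_1,\dots,\chi_m\in\fa^*$ and, for $\mu$-almost every $(g,x)$, a splitting $T_xM=\bigoplus E_i$ such that
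\[
\frac1t\log\|D_x\gamma(e^{tX}g)\,v\|\xrightarrow[t\to\pm\infty]{}\chi_i(X)\qquad(X\in\fa,\ v\in E_i\setminus\{0\}).
\]
The $E_i$ are complex subspaces, so that
\begin{equation}\label{eq:m}
m\leq n .
\end{equation}
If $w\in G$ normalizes $A$, then $w_*\mu$ is a measure of the same kind. Its functionals are the $\chi_i\circ\Ad(w)^{-1}$, since $w$ conjugates the two cocycles.

\subsection{Contracting sequences and their basins}

From now until the end of Section \ref{s:gluing}, $\mu$ is attracting. We fix $X$ as in the definition, put $a=e^X$, and choose constants such that
\[
0<\kappa<-\chi_i(X)<\Lambda\qquad(1\leq i\leq m).
\]
Conjugation by $a$ contracts $N^-$ and $N^-_{\C}$. Once $g$ is given, we write $\gamma_j=\gamma(a^jg)$ and $d_j=d_{a^jg}$. We often use Poincar\'e recurrence in the following form: if $\theta$ is a measurable real function on $G/\Gamma$, then for almost every $g$ the number $\theta(g)$ is a cluster value of the sequence $\theta(a^jg)$.

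\begin{definition}
A pair $(g,x)$ is \emph{regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] For every compact $C\subset G$, we have $\sup_{h\in C}|\gamma(ha^jg)\gamma_j^{-1}|=o(j)$.
\item[(R2)] For every $\epsilon>0$ there is $C_\epsilon\geq1$ such that, for all $j,l\geq0$ and $y\in M$,
\[
d_j(x,y)\leq C_\epsilon^{-1}e^{-\epsilon j}\ \Longrightarrow\ d_{j+l}(x,y)\leq C_\epsilon\, e^{\epsilon j-\kappa l}\,d_j(x,y).
\]
\end{itemize}
\end{definition}

For $\mu$-almost every point the pair is regular, and $C_\epsilon$ can be chosen measurably. Indeed, (R1) follows from \eqref{eq:integrable} and Birkhoff's theorem. Condition (R2) is the stable manifold theorem \cite{Rue} in the case where all exponents are negative. Let us recall why it holds. The derivatives at $\gamma_jx$ of the maps $\gamma_{j+1}\gamma_j^{-1}$ contract by a fixed factor smaller than $e^{-\kappa}$ for suitable Lyapunov norms, which differ from the given norms by factors $e^{o(j)}$. The second derivatives are bounded by $e^{o(j)}$ on balls of radius $e^{-o(j)}$. So the maps themselves contract by $e^{-\kappa}$ on Lyapunov balls of radius $e^{-o(j)}$, and (R2) follows by iteration.

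Thus $(\gamma_j)$ contracts a neighborhood of $x$. For a regular pair we define its \emph{basin}, and some balls, by
\[
W(g,x)=\Big\{y\in M:\limsup_{j\to\infty}\tfrac1j\log d_j(x,y)<0\Big\},\qquad
B_j(\epsilon)=\{y:d_j(x,y)<e^{-\epsilon j}\}.
\]
The set $B_j(\epsilon)$ is the preimage under $\gamma_j$ of a ball of $M$. Condition (R2) has three immediate consequences. The basin is open. For each $\epsilon>0$ it contains $B_j(\epsilon)$ when $j$ is large. Finally, $d_j(x,\cdot)=O(e^{-\kappa j})$ uniformly on its compact subsets.

\begin{definition}
We denote by $\Pol(g,x)$ the space of holomorphic functions $f$ on $W(g,x)$ such that, for every $\epsilon>0$,
\[
\limsup_{j\to\infty}\ \frac1j\log\sup_{B_j(\epsilon)}|f|\leq\Lambda .
\]
\end{definition}

These objects are $\Gamma$-equivariant. They also depend very little on the pair.

\begin{lemma}\label{lem:same}
Let $(g,x)$ and $(g',x')$ be regular pairs with $g'\in AN^-g$ and $x'\in W(g,x)$. Then $W(g',x')=W(g,x)$ and $\Pol(g',x')=\Pol(g,x)$.
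\end{lemma}

\begin{proof}
Write $g'=hg$. The sequence $a^jha^{-j}$ is bounded. By (R1), the distances $d_{a^jg'}$ and $d_{a^jg}$ are therefore $e^{o(j)}$-bi-Lipschitz. Since $d_j(x,x')=O(e^{-\kappa j})$, the basins coincide. For $\epsilon<\kappa$ and $j$ large, the ball $B_j(\epsilon)$ of either pair lies in the ball $B_j(\epsilon/2)$ of the other. So the growth conditions coincide too.
\end{proof}

\subsection{The boundary map}

Let $M^{[k]}$ be the complex manifold of subsets of $M$ with exactly $k$ elements.

\begin{proposition}\label{prop:boundary}
There are $k\geq1$ and a measurable $\Gamma$-equivariant map $\Phi:G/P\to M^{[k]}$ with the following properties, where $F(g)=\Phi(g^{-1}P)$.
\begin{enumerate}
\item The measure $\bar\mu$ on $M^\alpha$ which projects to the Haar measure and is uniform on each $F(g)$ is an average of finitely many attracting measures, all with functionals $\chi_1,\dots,\chi_m$.
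\item For almost every $g$, the pairs $(g,x)$ with $x\in F(g)$ are regular and their basins are pairwise disjoint.
\end{enumerate}
\end{proposition}

\begin{proof}
Disintegrate $\mu$ into probability measures $\mu_g$ on $M$. They satisfy $\mu_{g\gamma^{-1}}=\gamma_*\mu_g$ and, for each $h\in AN$, $\mu_{hg}=\mu_g$ almost everywhere. Let $\theta_\rho(g)$ be the supremum of the $\mu_g$-masses of the $d_g$-balls of radius $\rho$.

For almost every $g$ there is a regular pair $(g,x)$ with $x$ in the support of $\mu_g$. Let $V\subset W(g,x)$ be a compact neighborhood of $x$. Its $d_j$-diameter tends to $0$, so $\theta_\rho(a^jg)\geq\mu_g(V)>0$ for large $j$. By recurrence, $\theta_\rho(g)\geq\mu_g(V)$ for all rational $\rho>0$. As $M$ is compact, $\mu_g$ has an atom. The function $(g,x)\mapsto\mu_g(\{x\})$ is $A$-invariant, hence $\mu$-almost everywhere constant. So $\mu_g$ is the uniform measure on a finite set $F_\mu(g)$ of constant cardinality.

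Let $\mu'$ be an attracting measure with the same functionals, possibly equal to $\mu$. The least $d_g$-distance between distinct points of $F_\mu(g)\cup F_{\mu'}(g)$ is a positive function on $G/\Gamma$ (we set it equal to $1$ if there is a single point). By recurrence it does not tend to $0$ along $a^jg$, for almost every $g$. Hence distinct points of this union have disjoint basins.

For $z\in Z$, the measure $z_*\mu$ is attracting, with the same functionals as $\mu$. The basins of its atoms form a subset of $M^\alpha\simeq\cD\times M$ of positive volume. Distinct ergodic measures $z_*\mu$ have disjoint sets of atoms in almost every fiber, so the corresponding subsets are disjoint up to null sets. There are therefore only countably many measures $z_*\mu$. The stabilizer of $\mu$ is a closed subgroup of countable index in the compact group $Z$, so it has finite index.

Let $\bar\mu$ be the average of the measures $z_*\mu$, and let $F(g)$ be its set of atoms over $g$. Since $\bar\mu$ is $P$-invariant, $F$ agrees almost everywhere with a function of $g^{-1}P$. This defines $\Phi$.
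\end{proof}

We restrict $\Phi$ to an invariant set of full measure on which it is exactly equivariant. Then $F(pg)=F(g)$ and $F(g\gamma^{-1})=\gamma F(g)$ for all $p\in P$ and $\gamma\in\Gamma$.

\begin{lemma}\label{lem:branches}
There is a set $G_0\subset G$ of full measure with the following property. If $u\in N^-$ and $g,ug\in G_0$, then for each $x\in F(g)$ the basin $W(g,x)$ contains exactly one point of $F(ug)$.
\end{lemma}

\begin{proof}
By Lusin's theorem and (R2), there are $\rho>0$ and a compact set $\cK\subset\cD$, filling more than half of the volume of $\cD$, with two properties. The map $F$ is continuous on $\cK$. For $g\in\cK$ and $x\in F(g)$, the pair $(g,x)$ is regular and its basin contains the $d$-ball of radius $\rho$ around $x$. Let $G_0$ be a set of full measure, invariant under $a$ and $\Gamma$, whose points satisfy Proposition \ref{prop:boundary}(2) and visit $\cK\Gamma$ under $a$ with frequency greater than $1/2$. It exists because $a$ is ergodic on $G/\Gamma$.

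If $g,ug\in G_0$, there are infinitely many $j$ for which both $a^jg$ and $a^jug$ lie in $\cK\Gamma$. For these $j$, write $a^jg=g_j\gamma_j$ with $g_j\in\cK$, and $u_j=a^jua^{-j}$. Then $u_jg_j\in\cK\Gamma$ and $u_j\to e$. The sets $\cK\gamma$ are compact, disjoint and locally finite, so $u_jg_j\in\cK$ when $j$ is large. By uniform continuity, the set $F(u_jg_j)=\gamma_jF(ug)$ is then $\rho$-close to $F(g_j)=\gamma_jF(g)$. Hence it meets $W(g_j,\gamma_jx)$, which equals $\gamma_jW(g,x)$ by Lemma \ref{lem:same}.

So each of the $k$ disjoint basins $W(g,x)$ meets the set $F(ug)$, which has $k$ elements.
\end{proof}

We denote this point by $h_{g,x}(u)$. The map $x\mapsto h_{g,x}(u)$ is a bijection from $F(g)$ to $F(ug)$. By Lemma \ref{lem:same}, whenever the elements of $G$ involved lie in $G_0$, we have for $u,v\in N^-$ and $t\in A$:
\begin{align}
h_{vg,x'}(u)&=h_{g,x}(uv), & \Pol(vg,x')&=\Pol(g,x), &&\text{where }x'=h_{g,x}(v),\label{eq:translate}\\
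h_{tg,x}(tut^{-1})&=h_{g,x}(u), & \Pol(tg,x)&=\Pol(g,x).\label{eq:dilate}
\end{align}

\subsection{Holomorphic functions on a basin}

\begin{proposition}\label{prop:functions}
For almost every $g$ and every $x\in F(g)$, the space $\Pol(g,x)$ is finite-dimensional, contains a system of local coordinates at $x$, and separates the points of $W(g,x)$. It has a basis which depends measurably on $(g,x)$.
\end{proposition}

\begin{proof}
Write $W$ and $\Pol$ for $W(g,x)$ and $\Pol(g,x)$. Fix an integer $q\geq1$ with $(q+1)\kappa>\Lambda$. We use the charts $\gamma_j^{-1}\circ\psi_{\gamma_jx}$, which are centered at $x$ and uniformly bi-Lipschitz for $d_j$.

\smallskip
\emph{An element of $\Pol$ is determined by its $q$-jet at $x$.} Suppose that this jet vanishes, and choose $\epsilon>0$ with $(q+1)(\kappa-\epsilon)>\Lambda$. For $y\in W$ and $j$ large, Schwarz's lemma in $B_j(\epsilon)$ gives
\[
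|f(y)|\leq e^{(\Lambda+o(1))j}\big(Ce^{(\epsilon-\kappa)j}\big)^{q+1}.
\]
The right-hand side tends to $0$, so $f=0$.

\smallskip
\emph{Construction of elements of $\Pol$.} Let $J$ be the space of $q$-jets at $x$ of holomorphic functions vanishing at $x$. For $\xi\in J$, let $T_j$ be the polynomial of degree at most $q$ in the $j$-th chart whose jet is $\xi$, and let $\|\xi\|_j$ be its norm. These norms are those of a linear cocycle over $a$ to which Oseledets' theorem applies. Let $J_0\subset J$ be the sum of the Oseledets spaces with exponent at most $\Lambda$. The projection $J\to T_x^*M$ is equivariant, so it sends each Oseledets space into the space with the same exponent. The exponents on $T^*_xM$ are the numbers $-\chi_i(X)<\Lambda$. Hence $J_0$ surjects onto $T_x^*M$.

Let $\xi\in J_0$. By (R1), both $T_j$ and $T_{j+1}$ are defined on a $d_j$-ball around $x$ of radius $e^{-o(j)}$, where they are bounded by $e^{(\Lambda+o(1))j}$. They have the same $q$-jet at $x$. So on a ball of this kind,
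\begin{equation}\label{eq:telescope}
|T_{j+1}(y)-T_j(y)|\leq e^{(\Lambda+o(1))j}\,d_j(x,y)^{q+1}.
\end{equation}
By the choice of $q$, the sequence $T_j$ converges locally uniformly on $W$ to a holomorphic function $f_\xi$ whose $q$-jet is $\xi$.

Let $y\in B_j(\epsilon)$ with $j$ large. Condition (R2) for $\epsilon/2$ gives $d_{j+l}(x,y)\leq Ce^{-\epsilon j/2-\kappa l}$ for all $l\geq0$. So \eqref{eq:telescope} applies to $y$ at all times $j+l$, and
\[
|f_\xi(y)|\leq|T_j(y)|+\sum_{l\geq0}e^{(\Lambda+o(1))(j+l)}\,C^{q+1}e^{-(q+1)\kappa l}\leq e^{(\Lambda+o(1))j}.
\]
Thus $f_\xi\in\Pol$, and $\Pol$ contains local coordinates at $x$. Conversely, if $f\in\Pol$, Cauchy's estimates in $B_j(\epsilon)$ show that the jet of $f-f(x)$ has exponent at most $\Lambda+q\epsilon$ for every $\epsilon$. Therefore $\Pol=\C\oplus\{f_\xi:\xi\in J_0\}$, and this description provides a measurable basis.

\smallskip
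\emph{Separation of points.} By the inverse function theorem, there is a positive measurable function $\sigma$ on $G/\Gamma$ such that, for $x\in F(g)$, the $d_g$-ball of radius $\sigma(g)$ around $x$ lies in $W(g,x)$ and its points are separated by $\Pol(g,x)$. By recurrence, $\sigma(a^jg)$ does not tend to $0$. So for any two points of $W$ there is $j$ such that both lie in the $d_j$-ball of radius $\sigma(a^jg)$ around $x$. They are separated by $\Pol(a^jg,x)=\Pol$.
\end{proof}

\section{Atlas of maximal charts}\label{s:atlas}

So far $h_{g,x}$ is only a measurable map on $N^-$. The goal of this section is the following.

\begin{proposition}\label{prop:atlas}
For almost every $g$ and every $x\in F(g)$, there is a holomorphic map
\[
H_{g,x}:N^-_{\C}\to W(g,x)
\]
which agrees with $h_{g,x}$ almost everywhere on $N^-$.
\end{proposition}

We call the maps $H_{g,x}$ \emph{maximal charts}, by analogy with \cite{Pec}. They need not be injective, because $\Phi$ may factor through a smaller flag manifold.

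\subsection{Along a root group}

A function on a simply connected nilpotent group is called polynomial if it is so in exponential coordinates. The next lemma is the only place in the proof of Theorem \ref{thm:attracting} where we need a non-trivial element of $A$ in the kernel of a root.

\begin{lemma}\label{lem:root}
Let $\beta$ be a negative root and $U=U^\beta$. There is a finite-dimensional space $\cL$ of polynomial functions on $U$ such that, for almost every $g$, all $x\in F(g)$ and all $f\in\Pol(g,x)$, the function $f\circ h_{g,x}$ agrees almost everywhere on $U$ with an element of $\cL$.
\end{lemma}

\begin{proof}
For almost every $g$, we have $ug\in G_0$ for almost every $u\in U$. Let $L^0(U)$ be the space of classes of measurable complex functions on $U$, with the topology of local convergence in measure. Let $\cL(g)\subset L^0(U)$ be spanned by the restrictions of the functions $f\circ h_{g,x}$, for $x\in F(g)$ and $f\in\Pol(g,x)$. This space is finite-dimensional and depends only on $g\Gamma$. It is determined by its distances to the points of a countable dense subset of $L^0(U)$, and these are measurable functions of $g$.

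Since $\Rk_{\R}G\geq2$, there is $t\neq e$ in $\exp(\ker\beta)$. It centralizes $U$, so \eqref{eq:dilate} gives $\cL(tg)=\cL(g)$ almost everywhere. By Moore's theorem, $t$ is ergodic on $G/\Gamma$. Hence $\cL(g)$ is almost everywhere equal to a fixed space $\cL$.

By \eqref{eq:translate}, the space $\cL$ is invariant under every right translation $R_v$ with $v\in U$. By \eqref{eq:dilate}, it is invariant under conjugation of the variable by $a$. The representation $v\mapsto R_v|_{\cL}$ is continuous, because translations act continuously on $L^0(U)$. The operator $R_v|_{\cL}$ is conjugate to $R_{a^jva^{-j}}|_{\cL}$, which tends to the identity, so it is unipotent. It follows that the representation is polynomial.

Let $(\varphi_i)$ be a basis of $\cL$ and let $\varphi\in\cL$. There are polynomials $b_i$ such that, for every $v$, we have $\varphi(uv)=\sum b_i(v)\varphi_i(u)$ for almost every $u$. By Fubini's theorem, this holds for some $u$ and almost every $v$. So $\varphi$ agrees almost everywhere with a polynomial.
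\end{proof}

\subsection{Along the whole cell}

\begin{lemma}\label{lem:polynomial}
For almost every $g$, all $x\in F(g)$ and all $f\in\Pol(g,x)$, the function $f\circ h_{g,x}$ agrees almost everywhere on $N^-$ with a polynomial $p_f$.
\end{lemma}

\begin{proof}
Choose $X'\in\fa$ such that non-proportional negative roots have distinct slopes $\beta(X')/\beta(X)$. List the distinct groups $U^\beta\subset N^-$ as $U_1,\dots,U_s$ by increasing slope. The slope of a sum of two non-proportional negative roots lies strictly between their slopes. So $N_i=U_i\cdots U_s$ is a group, and $N_i=U_i\ltimes N_{i+1}$. We prove the statement for $N_i$ in place of $N^-=N_1$, by decreasing induction on $i$. The case $i=s$ is Lemma \ref{lem:root}.

Assume the statement for $N_{i+1}$, and put $\varphi(u,v)=f(h_{g,x}(uv))$ for $u\in U_i$ and $v\in N_{i+1}$. For almost every $g$, Fubini's theorem gives the following two facts.

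First, for almost every $v$, Lemma \ref{lem:root} holds at $vg$. By \eqref{eq:translate}, the function $\varphi(\cdot,v)$ then belongs to the space $\cL$ of $U_i$. Second, for almost every $u$, the induction hypothesis holds at $ug$. Since $uv=(uvu^{-1})u$, formula \eqref{eq:translate} shows that $\varphi(u,\cdot)$ agrees almost everywhere with a polynomial.

Choose $u_1,\dots,u_l\in U_i$, with $l=\dim\cL$, such that evaluation at these points is an isomorphism $\cL\to\C^l$. Almost every choice is suitable. We may also require that each $\varphi(u_\nu,\cdot)$ be almost everywhere polynomial and that, for almost every $v$, the function $\varphi(\cdot,v)$ agree at each $u_\nu$ with its polynomial representative. If $(\varphi_\nu)$ is the basis of $\cL$ dual to these evaluations, then
\[
\varphi(u,v)=\sum_{\nu}\varphi_\nu(u)\,\varphi(u_\nu,v)
\]
almost everywhere. So $\varphi$ agrees almost everywhere with a polynomial.
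\end{proof}

\subsection{Going backward}

We now prove Proposition \ref{prop:atlas}. We regard each $p_f$ as a holomorphic polynomial on $N^-_{\C}$. Given $(g,x)$, we call \emph{lift} a holomorphic map $H$ from an open set $O\subset N^-_{\C}$ to $W(g,x)$ such that
\[
f\circ H=p_f\quad\text{for all }f\in\Pol(g,x).
\]
Since $\Pol(g,x)$ separates points, two lifts agree where both are defined, and a lift agrees with $h_{g,x}$ almost everywhere on $O\cap N^-$. So we only need lifts whose domains cover $N^-_{\C}$.

We first find a lift near the identity. Consider a measurable map from $N^-$ to a separable metric space, and push the Haar measure forward to its graph. Almost every point of the graph lies in the support of this measure. We apply this to the maps $u\mapsto F(ug)$ and use Fubini's theorem. For almost every $g$, we obtain that for all neighborhoods $O$ of $e$ in $N^-$ and $V\subset W(g,x)$ of $x\in F(g)$,
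\begin{equation}\label{eq:density}
\{u\in O: h_{g,x}(u)\in V\}\quad\text{has positive measure.}
\end{equation}
In particular $p_f(e)=f(x)$ for all $f$. Let $f_1,\dots,f_n\in\Pol(g,x)$ be coordinates on a neighborhood $V$ of $x$. The map
\[
H=\big((f_1,\dots,f_n)|_V\big)^{-1}\circ(p_{f_1},\dots,p_{f_n})
\]
is defined on a ball centered at $e$ in $N^-_{\C}$. By \eqref{eq:density}, it agrees with $h_{g,x}$ on a subset of positive measure of $N^-$. The identity principle gives $f\circ H=p_f$ for every $f\in\Pol(g,x)$, so $H$ is a lift.

All the data used here are measurable. So there is a positive measurable function $\rho$ on $G/\Gamma$ such that, for each $x\in F(g)$, a lift exists on the ball $O_{\rho(g)}$ of radius $\rho(g)$ in exponential coordinates.

The pairs $(a^jg,x)$ and $(g,x)$ have the same basin and the same space of functions. By \eqref{eq:dilate}, if $H$ is a lift for $(a^jg,x)$, then $u\mapsto H(a^jua^{-j})$ is a lift for $(g,x)$. Thus $(g,x)$ has a lift on
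\[
a^{-j}\,O_{\rho(a^jg)}\,a^j
\]
for every $j\geq0$. By recurrence, $\rho(a^jg)$ does not tend to $0$. Since $a$ contracts $N^-_{\C}$, these open sets cover $N^-_{\C}$. This proves Proposition \ref{prop:atlas}. \qed

\section{Gluing the maximal charts}\label{s:gluing}

In this section we prove Theorem \ref{thm:attracting}.

\subsection{Extension of the boundary map}

For almost every $g$, the points $H_{g,x}(u)$ with $x\in F(g)$ lie in disjoint basins, so they are distinct. The formula
\[
\Phi_g(c_g(u))=\{H_{g,x}(u):x\in F(g)\}
\]
therefore defines a holomorphic map $\Phi_g:Y_g\to M^{[k]}$. For almost every $u\in N^-$, the right-hand side is $F(ug)=\Phi(c_g(u))$. Hence $\Phi_g=\Phi$ almost everywhere on $Y_{\R}$.

By Lemma \ref{lem:cells} and the identity principle, any two maps $\Phi_g$ and $\Phi_{g'}$ agree on $Y_g\cap Y_{g'}$, and their domains cover $Y$. So $\Phi$ extends to a holomorphic map $\Phi:Y\to M^{[k]}$. The extension is $\Gamma$-equivariant, again by the identity principle.

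The set $\{(y,x)\in Y\times M:x\in\Phi(y)\}$ is an unramified covering of $Y$, which is simply connected. It is thus the union of the graphs of $k$ holomorphic maps $Y\to M$, and $\Gamma$ permutes these graphs. Let $\phi$ be one of the maps and let $\Gamma'$ be the stabilizer of its graph. Then $\Gamma'$ has finite index and $\phi$ is $\Gamma'$-equivariant.

\subsection{Conclusion}

The set $\mathcal R=\{(y,y'):\phi(y)=\phi(y')\}$ is a closed analytic subset of $Y\times Y$, so it is algebraic by Chow's theorem. It is invariant under $\Gamma'$, which is Zariski dense in $G_{\C}$. So $\mathcal R$ is a $G_{\C}$-invariant equivalence relation. Its classes are the fibers of the projection $Y\to G_{\C}/Q$ for some subgroup $Q\supset P_{\C}$, and such a subgroup is parabolic. Therefore $\phi$ induces an injective $\Gamma'$-equivariant holomorphic map $G_{\C}/Q\to M$.

It remains to check that $Q\neq G_{\C}$. Otherwise $\phi$ is a constant $x_0$. The orbit $\Gamma x_0$ is then finite and contained in almost every $F(g)$. The $G$-invariant probability measure on $(G\times\Gamma x_0)/\Gamma$ is $A$-ergodic by Moore's theorem, and absolutely continuous with respect to $\bar\mu$. It is therefore an ergodic component of $\bar\mu$, with functionals $\chi_1,\dots,\chi_m$. As it is $G$-invariant, this set of functionals is invariant under the Weyl group, so its sum is zero. This contradicts $\chi_i(X)<0$, and Theorem \ref{thm:attracting} is proved. \qed

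\section{Existence of an attracting measure}\label{s:existence}

We now return to an arbitrary holomorphic action with infinite image. Recall that $\Aut(M)$, with the compact-open topology, is a complex Lie group acting holomorphically on $M$ \cite{BM}.

\subsection{Bounded actions}

We use the following consequence of Margulis' superrigidity and arithmeticity theorems (see \cite[Chapters VIII and IX]{Mar} and \cite[\S7]{BFH1}).

\begin{theorem*}[Margulis]
If a lattice of $G$ has a homomorphism with dense image to a compact connected Lie group $K$, then $K$ is semisimple and every simple factor of $\mathfrak k\otimes\C$ is isomorphic to $\s$.
\end{theorem*}

\begin{proposition}\label{prop:bounded}
If $\alpha(\Gamma)$ is infinite and relatively compact, then $n\geq\vc(G)$. If equality holds, $M$ is a flag variety of $G_{\C}$.
\end{proposition}

\begin{proof}
Let $K$ be the identity component of the closure of $\alpha(\Gamma)$. It is non-trivial, and a finite index subgroup of $\Gamma$ has dense image in it. The inclusion of $\mathfrak k$ into the complex Lie algebra of $\Aut(M)$ extends to a non-zero homomorphism defined on $\mathfrak k\otimes\C$. By Margulis' theorem, the simply connected complex group with Lie algebra $\s$ acts non-trivially on $M$. We conclude by Lemma \ref{lem:minimal}(2).
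\end{proof}

\subsection{Unbounded actions}

We need two results on smooth actions of $\Gamma$ on closed manifolds. The first is proved in \cite{BFH1} for uniform lattices and in \cite{BFH2} in general. It combines the construction of a measure from exponential growth of derivatives with strong property (T) \cite{dlS}.

\begin{theorem*}[Brown--Fisher--Hurtado]
If the action preserves no continuous Riemannian metric, then $M^\alpha$ carries an ergodic $A$-invariant probability measure which projects to the Haar measure and has a non-zero fiberwise Lyapunov functional.
\end{theorem*}

Given such a measure, a root is called \emph{resonant} if it is a positive multiple of one of the $\chi_i$. The second result is the invariance principle of \cite{BRHW1}.

\begin{theorem*}[Brown--Rodriguez Hertz--Wang]
An ergodic $A$-invariant probability measure on $M^\alpha$ which projects to the Haar measure is invariant under $U^\beta$ for every non-resonant root $\beta$.
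\end{theorem*}

\begin{proposition}\label{prop:unbounded}
If $\alpha(\Gamma)$ is not relatively compact, then $n\geq r(G)$. If equality holds, $M^\alpha$ carries an attracting measure.
\end{proposition}

\begin{proof}
A group of automorphisms preserving a continuous Riemannian metric is relatively compact in $\Aut(M)$, by the theorems of Ascoli and Weierstrass. So the first theorem provides a measure $\mu$, whose functionals $\chi_1,\dots,\chi_m$ are not all zero.

By \cite[Th\'eor\`eme 7.2]{BT}, there is a split simple subalgebra $\g'\subset\g$ with Cartan subalgebra $\fa$ and root system $\Sigma'$. Let $\h$ be the intersection of $\g'$ with the Lie algebra of the stabilizer of $\mu$. It contains $\fa$ and, by the invariance principle, the root line of every non-resonant root of $\Sigma'$. Let $\nu$ be the number of resonant roots in $\Sigma'$. Distinct roots of $\Sigma'$ are not positively proportional, so \eqref{eq:m} gives
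\[
\codim_{\g'}\h\leq\nu\leq m\leq n .
\]

Suppose that $\h=\g'$. Then $\mu$ is invariant under representatives of all elements of the Weyl group, and so is the set of the $\chi_i$. Lemma \ref{lem:minimal}(3) gives $n\geq m>r(G)$.

Suppose now that $\h\neq\g'$. Lemma \ref{lem:minimal}(1), applied to the complexifications, gives $\codim_{\g'}\h\geq r(G)$. So $n\geq r(G)$ in both cases.

If $n=r(G)$, we are in the second case and all the above inequalities are equalities. Then $\h$ is parabolic, and its roots are exactly the non-resonant roots of $\Sigma'$. After translating $\mu$ by an element of the normalizer of $A$, we may assume that all positive roots are non-resonant. The invariance principle shows that $\mu$ is $N$-invariant. Since $\nu=m$, every $\chi_i$ is a positive multiple of a resonant root, and these roots are negative. So all the $\chi_i$ are negative on the open positive chamber, and $\mu$ is attracting.
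\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\alpha(\Gamma)$ is relatively compact, the theorem follows from Proposition \ref{prop:bounded} and \eqref{eq:numbers}. Otherwise $n\geq r(G)$ by Proposition \ref{prop:unbounded}. If $n=r(G)$, this proposition and Theorem \ref{thm:attracting} give an injective $\Gamma'$-equivariant holomorphic map $G_{\C}/Q\to M$, where $G_{\C}/Q$ is a flag variety. We then have
\[
n\geq\dim G_{\C}/Q\geq\vc(G)\geq r(G)=n .
\]
An injective holomorphic map between manifolds of the same dimension is an open embedding. Its image is compact and $M$ is connected, so it is a biholomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
By \eqref{eq:numbers} and Theorem \ref{thm:main}, we have $n=r(G)$ and $M$ is a flag variety of $G_{\C}$. In particular $\vc(G)=n$. The table shows that $\vc(G)$ is at least the rank of $\s$, with equality only in type $A$. The rank of $\s$ is itself at least $\Rk_{\R}G=n$. So $\s\simeq\mathfrak{sl}(n+1,\C)$, and $\g$ is split or complex. The only flag varieties of dimension $n$ in this type are $\C P^n$ and its dual.
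\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qs}]
The lattice acts with infinite image on a flag variety of dimension $\vc(G)$. Conversely, consider an action with infinite image in dimension $n<\vc(G)$. After passing to a finite index subgroup, we may assume that the manifold is connected. Since $\vc(G)\leq r(G)+1$, Theorem \ref{thm:main} shows that $n=r(G)$ and that the manifold is a flag variety of $G_{\C}$. This contradicts $n<\vc(G)$.
\end{proof}

\end{document}
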